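# Continuity of SRB entropy is equivalent to strong statistical stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_n\to f$ be $C^r$ maps of a compact manifold, $r>1$, with arbitrary critical sets. Suppose that SRB measures $\mu_n$ of $f_n$ converge weakly to an absolutely continuous measure $\mu$ with positive Lyapunov exponents. We prove that the entropies converge if and only if $\mu_n\to\mu$ in total variation. For ergodic $\mu$, the loss of entropy lies asymptotically between $(1-1/r)\lambda_{\min}(\mu)$ and $h_\mu(f)$ times the total variation distance, and both constants are optimal. For $C^\infty$ maps in dimension one we obtain an exact formula. This replaces the continuity theorem of Alves, Oliveira and Tahzibi by a necessary and sufficient condition, and answers a question raised in their paper.

## 1. Introduction

### 1.1. Known results

We write *acip* for absolutely continuous invariant probability measure. Alves, Oliveira and Tahzibi [AOT, Theorem B] proved that the entropy of an acip varies continuously in a family of $C^2$ maps under three assumptions:

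- the measures come from full-branch expanding induced maps on a common disc;
- the expansion and distortion constants of the induced maps are uniform;
- the return times vary continuously in $L^1$.

Their result applies to Viana maps. They also observed that "in the presence of critical points it is not clear whether the continuous variation of absolutely continuous invariant measures implies the continuous variation of their entropy or not."

The later results closest to ours are of three kinds.

*Sufficient conditions for continuity.* Uniform tail estimates give continuity for Benedicks–Carleson quadratic maps [F], for diffeomorphisms with Gibbs–Markov structures [ACF], and for Rovella maps [AS]. For piecewise expanding maps, Alves and Pumariño [AP] deduce continuity of entropy from $L^1$ continuity of the densities. They also assume that the densities are bounded in $L^p$ and that the log-Jacobians lie in $L^q$, with $1/p+1/q<1$. Alves and Etubi [AE] give a modulus of continuity for such maps.

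*Semicontinuity on the interval.* Dobbs and Todd [DT] prove almost upper semicontinuity of the free energy for piecewise monotone families. In particular, a limit of quadratic maps whose acips have entropy bounded away from zero has an acip.

*Entropy and exponents.* Buzzi, Crovisier and Sarig [BCS] showed for surface diffeomorphisms that a drop in Lyapunov exponents forces a drop in entropy; see also [BLT]. Delplanque and Li proved versions for maps with arbitrary critical sets, in dimension one [DL1] and in higher dimension [DL2]. Their entropy bounds are expressed through an auxiliary decomposition of the limit measure, rather than through densities.

To my knowledge, no necessary and sufficient condition was known, and the question of [AOT] had not been answered in general.

### 1.2. Setting

Let $M$ be a closed connected Riemannian manifold of dimension $d$, with normalized volume $m$. Smooth self-maps of a compact interval are included, by extending them to a circle with a continuous linear extension operator.

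For a $C^1$ map $f:M\to M$, put $J_f=|\det Df|$. Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. The Lyapunov exponents
$$\lambda_i(x)=\lim_{N\to\infty}\tfrac1N\log\sigma_i(Df^N(x))\in[-\infty,\infty)$$
exist almost everywhere for every invariant measure. Write
$$t^+=\max(t,0),\qquad \log^-t=\log^+(1/t),\qquad \Lambda=\sum_i\lambda_i,\qquad \Lambda^u=\sum_i\lambda_i^+ .$$

An invariant probability is *expanding* if $\lambda_d>0$ almost everywhere. It is *admissible* if its restriction to $\{\lambda_d>0\}$ is absolutely continuous. Every acip is admissible, and so is the measure on an attracting periodic orbit. Every SRB measure, in the sense of having absolutely continuous conditionals on unstable manifolds, is also admissible, since unstable manifolds are open where $\lambda_d>0$.

Throughout, $f_n\to f$ in $C^1$ and $\mu_n$ is an $f_n$-invariant probability. We write
$$h_n=h_{\mu_n}(f_n),\qquad \rho_n=\text{the density of the absolutely continuous part of }\mu_n .$$
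Unless stated otherwise, $\lambda_i$, $\Lambda$ and $\Lambda^u$ refer to the limit map $f$. For $1<r\le\infty$ we use the following hypothesis.

> **(H$_r$)** The sequence $(f_n)$ is bounded in $C^r$, each $\mu_n$ is admissible, and $\mu_n\to\mu$ weakly.

Non-integer $r$ refers to Hölder classes, and $1/\infty=0$. We assume nothing about the critical sets, recurrence to them, or inducing schemes. The $\mu_n$ need not be ergodic.

### 1.3. New results

**Theorem 1.** *Assume* (H$_r$) *and that $\mu$ is an expanding acip. Put $D_n=\sup_A|\mu_n(A)-\mu(A)|$. Then*
$$h_n\to h_\mu(f)\quad\Longleftrightarrow\quad D_n\to0 .$$
*If $\mu$ is ergodic, then*
$$\Big(1-\frac1r\Big)\lambda_d(\mu)\,D_n-o(1)\ \le\ h_\mu(f)-h_n\ \le\ h_\mu(f)\,D_n+o(1).\tag{1.1}$$
*For every $d\ge1$ and $r\in(1,\infty]$, each of the two bounds is attained by an example with $D_n\to1$.*

For acips, $D_n\to0$ means that the densities converge in $L^1$, which is known as *strong statistical stability*. Theorem 1 follows from two more general bounds. The first needs only $C^1$ convergence.

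**Theorem 2.**

(a) *For every finite $f$-invariant measure of the form $\rho m$,*
$$h_n\ge\int\Lambda\,\min(\rho_n,\rho)\,dm-o(1).$$

(b) *Suppose that the $\mu_n$ are acips with uniformly integrable densities, and that $\mu_n\to\mu$ weakly. If $\mu$ has no negative exponent, which is automatic for $d=1$, then $h_n\to h_\mu(f)$.*

Densities converging in $L^1$ are uniformly integrable. So (b) answers the question of [AOT] affirmatively for $L^1$ continuity, whenever the limit has no negative exponent. Section 6 shows that the answer is negative for weak continuity, and also when negative exponents are allowed.

The second bound is a Ruelle inequality with a defect term. The limit measure is arbitrary.

**Theorem 3.** *Assume* (H$_r$). *Let $\rho m$ be the absolutely continuous part of $\mu$, and put $\omega_n=\min(\rho_n,\rho)\,m$. Then*
$$h_n\le\int\Lambda^u\,d\mu-\Big(1-\frac1r\Big)\int\lambda_d^+\,d(\mu-\omega_n)+o(1).$$

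For $d=1$ and $r=\infty$ the two bounds coincide.

**Corollary 4.**

(a) *If $d=1$ and* (H$_\infty$) *holds, then $h_n=\int\lambda_1\,d\omega_n+o(1)$.*

(b) *For $0<a\le4$, let $\rho_a$ and $H(a)$ be the density and entropy of the acip of $x\mapsto ax(1-x)$ on $[0,1]$. Set both equal to zero if there is no acip. Then, at every parameter $a$,*
$$H(b)=H(a)\int_0^1\min(\rho_a,\rho_b)\,dx+o(1)\qquad(b\to a).$$

Finally, we recover [AOT, Theorem B] with only $C^1$ convergence, and remove the continuity of return times when the limit acip is unique.

**Corollary 5.** *Suppose that $\mu_n$ is the acip given by an induced map $F_n=f_n^{\tau_n}$ on a fixed disc, as in* [AOT], *with uniform expansion and distortion constants. Then $h_n\to h_\mu(f)$ in each of the following cases.*

(i) *The measure $\mu$ is given by such an induced map $F=f^\tau$, and $\tau_n\to\tau$ in $L^1$.*

(ii) *The $\tau_n$ are uniformly integrable, $\mu$ is the only acip of $f$, and $\mu$ has no negative exponent.*

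### 1.4. Method and standard tools

Theorem 2 is proved by adding to $\log J_f$ a coboundary built from the truncated density. For Theorem 3 we follow, under the transfer operator, the mean logarithm of the scale at which a density is regular. This functional is a logarithmic analogue of the oscillation seminorms of Keller [K] and Saussol [S]. Near the critical set we approximate the Jacobian by Taylor polynomials, in the spirit of Yomdin [Y].

We extend entropy homogeneously to finite invariant measures, so that it is additive. We use Ruelle's inequality [R]: $h_\nu(f)\le\int\Lambda^u\,d\nu$ for every invariant measure $\nu$ of a $C^1$ map. For a $C^1$ map $F$, define the continuous functions
$$\Sigma_F=\sum_{i=1}^d\log^+\sigma_i(DF),\qquad p_F=\log^+\sigma_d(DF).$$
The functions $\Sigma_F$ and $\Sigma_F-p_F$ are the maxima of $\log\|\wedge^jDF\|$ over $0\le j\le d$ and over $0\le j<d$ respectively. Both are therefore subadditive under composition. Ruelle's inequality and Kingman's theorem give, for all $N\ge1$,
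$$Nh_\nu(f)\le\int\Sigma_{f^N}\,d\nu,\tag{1.2}$$
$$Nh_\nu(f)\le\int(\Sigma_{f^N}-p_{f^N})\,d\nu\qquad\text{if }\lambda_d\le0\ \ \nu\text{-a.e.}\tag{1.3}$$

Both parts of the Lebesgue decomposition of an invariant measure $\nu$ are invariant. Indeed, $f$ maps null sets to null sets, so $f_*\nu^{\rm sing}$ is a singular measure bounded by $\nu$. Hence $f_*\nu^{\rm sing}\le\nu^{\rm sing}$, and the masses agree.

## 2. The lower bound

For a Borel function $\psi\ge0$, define the transfer operator at every point by
$$\mathcal L\psi(y)=\sum_{f(x)=y,\ J_f(x)>0}\frac{\psi(x)}{J_f(x)} .$$
By change of variables, $\mathcal L\psi$ is the density of $f_*(\psi\mathbf 1_{\{J_f>0\}}m)$. In particular, $\mathcal L$ induces a positive contraction of $L^1(m)$.

**Lemma 2.1.** *Let $f$ be $C^1$, put $J=J_f$, and let $\nu=\rho m$ be a finite invariant measure.*

(a) *We have $\nu\{J=0\}=0$ and $\mathcal L\rho=\rho$. Moreover $J\cdot(\rho\circ f)\ge\rho$ holds $\nu$-a.e.*

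(b) *We have $\log J\in L^1(\nu)$, $\Lambda\ge0$ $\nu$-a.e., and $h_\nu(f)\ge\int\log J\,d\nu=\int\Lambda\,d\nu$.*

(c) *For all $R,\delta>0$,*
$$\int\log J\,d\nu\ \ge\ \int_{\{\rho\le R\}}\log\max(J,\delta)\,d\nu-R\delta .$$

*Proof.* (a) By Sard's theorem, $f(\{J=0\})$ is $m$-null. Invariance gives $\nu\{J=0\}=0$, and hence $\mathcal L\rho=\rho$ almost everywhere. For $\nu$-a.e. $x$ this identity holds at $f(x)$. Keeping only the term indexed by $x$ gives the inequality.

(b) We use the following fact: if $u$ is finite and $u\circ f-u$ is bounded below, then $u\circ f-u$ is $\nu$-integrable with integral zero. To see this, truncate $u$ to $[-k,k]$. The truncated coboundary has integral zero and lies between $0$ and $u\circ f-u$. Fatou's lemma gives integrability, and dominated convergence gives the value zero.

Let $L\ge\max(1,\sup J)$ and $u=\log\rho$. By (a),
$$u\circ f-u\ge-\log J\ge-\log L .$$
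So $\log J$ is integrable, and $q=\log J+u\circ f-u\ge0$ satisfies $\int q\,d\nu=\int\log J\,d\nu$. By Birkhoff's theorem this equals $\int\Lambda\,d\nu$. Applying the same argument to the restriction of $\nu$ to the invariant set $\{\Lambda<0\}$ shows that this set is null.

The entropy bound is Rokhlin's argument. Normalize $\nu$, and partition $\{J>0\}$ into Borel sets $A_1,A_2,\dots$ on which $f$ is injective. Let $\mathcal B$ be the Borel $\sigma$-algebra. On $A_i$ we have
$$\nu(A_i\mid f^{-1}\mathcal B)=\frac{\mathcal L(\rho\mathbf 1_{A_i})\circ f}{\rho\circ f}=e^{-q}.$$
Let $\xi_k$ consist of $A_1,\dots,A_k$ and the complement of their union. Then
$$h_\nu(f)\ge H_\nu\Big(\xi_k\,\Big|\bigvee_{j\ge1}f^{-j}\xi_k\Big)\ge H_\nu(\xi_k\mid f^{-1}\mathcal B)\ge\int_{A_1\cup\dots\cup A_k}q\,d\nu .$$
Let $k\to\infty$.

(c) Put $v=\log^+(\rho/R)$. By (a), $v\circ f-v\ge-\log L$, so this coboundary has integral zero. Also by (a),
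$$\log J+v\circ f-v\ \ge\ \log\max(J,\rho/R)-v .$$
On $\{\rho>R\}$ the right side is nonnegative. On $\{\rho\le R\}$ it is at least
$$\log\max(J,\delta)-\log^+(R\delta/\rho).$$
Integrate against $\nu$ and use $\rho\log^+(R\delta/\rho)\le R\delta$. ∎

By (b) and Ruelle's inequality,
$$h_\nu(f)=\int\Lambda\,d\nu\qquad\text{for every acip }\nu\text{ with no negative exponent.}\tag{2.1}$$

**Lemma 2.2.** *Let $0\le\rho\in L^1(m)$. Every subsequence has a further subsequence along which:*

- *$\rho_n\mathbf 1_{\{\rho_n\le R\}}\to g_R$ in the weak-star topology of $L^\infty(m)$, for every integer $R\ge1$;*
- *$\min(\rho_n,\rho)\to w$ weakly in $L^1(m)$.*

*The functions $g_R$ increase to some $g\in L^1(m)$. We have $w\le g$, and $gm$ is $f$-invariant.*

*Proof.* The limits exist by weak compactness and a diagonal argument. The $g_R$ increase with $R$ and have integral at most $1$. Next,
$$\min(\rho_n,\rho)\le\rho_n\mathbf 1_{\{\rho_n\le R\}}+\rho\mathbf 1_{\{\rho_n>R\}} .$$
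Since $m\{\rho_n>R\}\le1/R$, the last term tends to $0$ in $L^1$ as $R\to\infty$, uniformly in $n$. Thus $w\le g$.

Choose a positive integer $L\ge\sup_n\|J_{f_n}\|_\infty$. By Lemma 2.1(a), $\rho_n\le L\,\rho_n\circ f_n$ almost everywhere. So for continuous $\varphi\ge0$, invariance gives
$$\int_{\{\rho_n\le R\}}\varphi\,\rho_n\,dm=\int_{\{\rho_n\circ f_n\le R\}}(\varphi\circ f_n)\rho_n\,dm\le\int_{\{\rho_n\le LR\}}(\varphi\circ f_n)\rho_n\,dm .$$
Letting $n\to\infty$ and then $R\to\infty$ yields $gm\le f_*(gm)$. The masses agree, so equality holds. ∎

**Proof of Theorem 2.** It suffices to work along subsequences as in Lemma 2.2. By Lemma 2.1,
$$h_n\ge h_{\rho_nm}(f_n)\ge\int_{\{\rho_n\le R\}}\rho_n\log\max(J_{f_n},\delta)\,dm-R\delta .$$
The functions $\log\max(J_{f_n},\delta)$ converge uniformly, and $\log J_f\in L^1(gm)$ by Lemma 2.1(b). Let $n\to\infty$, then $\delta\to0$, then $R\to\infty$. We obtain
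$$\liminf_n h_n\ge\int g\log J_f\,dm=\int\Lambda g\,dm.\tag{2.2}$$

Since $\Lambda\ge0$ a.e. on $\{g>0\}$ and $w\le g$, the right side is at least $\int\Lambda w\,dm$. This is the limit of $\int\Lambda\min(\rho_n,\rho)\,dm$, because $\Lambda$ is essentially bounded on $\{\rho>0\}$. This proves (a).

In (b), uniform integrability gives $gm=\mu$. So (2.1) and (2.2) give $\liminf h_n\ge h_\mu(f)$. Now apply (1.2) to $(f_n,\mu_n)$, and let $n\to\infty$ and then $N\to\infty$. This gives $\limsup h_n\le\int\Lambda^u\,d\mu=h_\mu(f)$. For $d=1$, the assumption on exponents follows from Lemma 2.1(b). ∎

## 3. Distortion near an arbitrary critical set

In Sections 3 and 4, fix $1<r<\infty$ and a $C^r$-bounded set $\mathcal F$ of self-maps of $M$. Put
$$s=r-1,\qquad\alpha=\min(1,s).$$
For $F\in\mathcal F$ write $J=J_F$ and $\sigma=\sigma_d(DF)$. All constants are uniform in $F\in\mathcal F$, and all balls are open.

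Choose $K\ge1$ such that $J/K\le\sigma\le K$ and both $J$ and $\sigma$ are $\alpha$-Hölder with constant $K$. Fix $u_*\in(0,1]$ less than half the injectivity radius. On any ball of radius $u_*$, orient $TM$ and $F^*TM$. Then $J=|\phi|$, where the signed determinant $\phi$ is uniformly bounded in $C^s$ in normal coordinates.

For $J(x)>0$ define
$$\gamma(x,u)=\min\Big\{1,\ 2\sup_{y\in B(x,u)}\frac{|J(y)-J(x)|}{J(x)}\Big\},\qquad Z(x,v)=\int_0^v\gamma(x,u)\frac{du}u .$$

We need two classical inequalities. Let $P$ be a real polynomial of degree at most $k$ on a Euclidean ball $B$ of radius $\ell$, and let $A=\sup_B|P|$. Markov's inequality and the Remez inequality of Brudnyi and Ganzburg [BG] give
$$\sup_B|\nabla P|\le C_{d,k}A/\ell,\qquad \big|\{x\in B:|P(x)|<\eta A\}\big|\le C_{d,k}\,\eta^{1/k}|B|.\tag{3.1}$$

**Lemma 3.1.** *Let $\varepsilon>0$. For all sufficiently small $\delta>0$, every $F\in\mathcal F$ and every $1$-Lipschitz function $v:M\to[0,u_*]$ satisfy*
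$$\int_{\{0<J<\delta\}}\Big(Z(x,v(x))-\big(\tfrac1s+\varepsilon\big)\log\frac1{J(x)}\Big)^+dm(x)\le\varepsilon\,m\{v>0\}.$$

*Proof.* Put $k=\lceil s\rceil$, and choose $\theta>0$ with $2\theta+\theta/s=\varepsilon/2$. For small $b=2^{-j}$, consider
$$Y_b=\{b/2<J\le b\}\cap\{v>0\}.$$
For $x\in Y_b$ we have $\gamma(x,u)\le4Ku^\alpha/b$. Therefore
$$Z(x,b^{1/\alpha})\le C,\qquad Z(x,v(x))\le C\log(1/b).\tag{3.2}$$

The function $\ell(x)=\min(v(x),b^{(1+\theta)/s})$ is $1$-Lipschitz. By the Vitali covering lemma, $\{v>0\}$ is covered by balls $B(x_i,\ell_i/2)$, where $\ell_i=\ell(x_i)>0$, such that the balls $B(x_i,\ell_i/10)$ are disjoint. These smaller balls lie in $\{v>0\}$. So the balls $B_i=B(x_i,\ell_i)$ satisfy
$$\sum_im(B_i)\le C\,m\{v>0\}.$$

In normal coordinates at $x_i$, Taylor's theorem gives a polynomial $P_i$ of degree at most $k$ with
$$\big|J-|P_i|\big|\le C\ell_i^s\le Cb^{1+\theta}\quad\text{on }B_i .$$
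Put $A_i=\sup_{B_i}|P_i|$, and define the exceptional set
$$X_b=\bigcup_i\{x\in B_i:|P_i(x)|<b^\theta A_i\}.$$
By (3.1),
$$m(X_b)\le Cb^{\theta/k}\,m\{v>0\}.\tag{3.3}$$

Let $x\in Y_b\setminus X_b$, and choose $i$ with $x\in B(x_i,\ell_i/2)$. Then $\ell(x)\le3\ell_i/2$ and
$$A_i\le b^{-\theta}|P_i(x)|\le Cb^{1-\theta}.$$
Suppose that $b^{2\theta}\le1/3$ and $\operatorname{dist}(x,y)<b^{2\theta}\ell(x)$. Then $y\in B_i$, and Markov's inequality gives
$$|J(y)-J(x)|\le CA_ib^{2\theta}+Cb^{1+\theta}\le Cb^{1+\theta}.$$
Hence $\gamma(x,u)\le Cb^\theta$ for $u\le b^{2\theta}\ell(x)$.

To estimate $Z(x,v(x))$, use (3.2) for $u\le b^{1/\alpha}$, the last bound for $b^{1/\alpha}<u\le b^{2\theta}\ell(x)$, and $\gamma\le1$ for the remaining $u$. Since $v/\ell\le b^{-(1+\theta)/s}$, we get
$$Z(x,v(x))\le C+Cb^\theta\log\frac1b+\log\frac{v(x)}{b^{2\theta}\ell(x)}\le C'+\Big(\frac1s+\frac\varepsilon2\Big)\log\frac1b .$$
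For small $b$ this is at most $(\frac1s+\varepsilon)\log(1/J(x))$.

So the integrand in the lemma vanishes on $Y_b\setminus X_b$. It also vanishes where $v=0$. By (3.2) and (3.3), the integral is at most
$$C\,m\{v>0\}\sum_{b=2^{-j}<2\delta}b^{\theta/k}\log(1/b),$$
and the sum tends to zero with $\delta$. ∎

For a Borel function $\psi:M\to[0,\infty]$ define
$$E_u\psi(x)=\inf_{B(x,u)}\psi .$$
We have $E_u\psi(x)\ge z$ if and only if $u\le\operatorname{dist}(x,\{\psi<z\})$. In particular, $E_u\psi(x)$ is a Borel function of $(x,u)$. It is finite if $\psi$ is integrable.

**Lemma 3.2.** *For $\varepsilon,\delta$ as in Lemma 3.1 and integrable Borel functions $\rho,\psi\ge0$,*
$$\int_{\{0<J<\delta\}}\int_0^{u_*}\gamma\,\min(\rho,E_u\psi)\,\frac{du}u\,dm\le\big(\tfrac1s+\varepsilon\big)\int_{\{0<J<\delta\}}\rho\log\frac1J\,dm+\varepsilon\|\psi\|_1 .$$

*Proof.* For $z>0$ put $v_z(x)=\min(u_*,\operatorname{dist}(x,\{\psi<z\}))$. This function is $1$-Lipschitz, and $\{v_z>0\}\subset\{\psi\ge z\}$. By Tonelli's theorem, the inner integral equals $\int_0^{\rho(x)}Z(x,v_z(x))\,dz$. This is at most
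$$\big(\tfrac1s+\varepsilon\big)\rho(x)\log\frac1{J(x)}+\int_0^\infty\Big(Z(x,v_z(x))-\big(\tfrac1s+\varepsilon\big)\log\frac1{J(x)}\Big)^+dz .$$
Integrate in $x$, apply Lemma 3.1 to each $v_z$, and use $\int_0^\infty m\{\psi\ge z\}\,dz=\|\psi\|_1$. ∎

## 4. The main inequality

For a finite measure $\nu$ put
$$S_t\nu(x)=\frac{\nu(B(x,t))}{m(B(x,t))},$$
and write $S_t\psi=S_t(\psi m)$. For fixed $t>0$, the operator $S_t$ is bounded from finite measures to bounded functions. Denote its norm by $C_t$.

The next proposition says that irregularity of an invariant density below a fixed scale reduces the integral of the log-Jacobian. The scale does not depend on the map or on the measure.

**Proposition 4.1.** *Let $0<c<1-1/r$ and $\varepsilon>0$. There is $t_0>0$ such that, for all $0<t\le t_0$, all $F\in\mathcal F$, and all $F$-invariant measures $\rho m$ of mass at most $1$,*
$$\int\rho\log J_F\,dm\le\int\Sigma_F\,\rho\,dm-c\int p_F\,(\rho-S_t\rho)^+dm+5\varepsilon .$$

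*Proof.* Since $1+1/s=r/(r-1)$, we may decrease $\varepsilon$ so that
$$c\,(1+1/s+2\varepsilon)\le1.\tag{4.1}$$
Choose $\delta\in(0,1)$ as in Lemma 3.1, with $\log(2K)\le\varepsilon\log(1/\delta)$. By Hölder continuity there is $u_0\in(0,u_*]$ such that
$$J(x)\ge\delta\quad\Longrightarrow\quad Z(x,u_0)\le\varepsilon\ \text{ and }\ \sigma\ge e^{-\varepsilon}\sigma(x)\text{ on }B(x,u_0).\tag{4.2}$$
Set $t_0=u_0/K$, and fix $t\le t_0$, $F$ and $\rho$. Let $\mathcal L$ be the transfer operator of $F$. By Lemma 2.1, $\rho=0$ a.e. on $\{J=0\}$, so this set does not contribute to the integrals below.

On $\{J>0\}$ define
$$a(x)=\begin{cases}e^{-\varepsilon}\sigma(x),&J(x)\ge\delta,\\ J(x)/(2K),&J(x)<\delta,\end{cases}\qquad\qquad\kappa(x,u)=(1-\gamma(x,u))\,\mathbf 1_{\{u\le u_0\}} .$$
Then $0<a\le K$. If $\kappa(x,u)>0$, then
$$\sigma(x')\ge a(x)\quad\text{and}\quad\frac1{J(x')}\ge\frac{\kappa(x,u)}{J(x)}\qquad\text{for all }x'\in B(x,u).\tag{4.3}$$
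Indeed, in this case $|J(x')/J(x)-1|\le\gamma(x,u)/2<1/2$, which gives the second inequality. The first follows from $\sigma\ge J/K$ if $J(x)<\delta$, and from (4.2) otherwise.

**Step 1: a pointwise inequality.** We claim that, for integrable Borel $\psi\ge0$, $y\in M$ and $z>0$,
$$E_z(\mathcal L\psi)(y)\ge\sum_{F(x)=y,\ J(x)>0}\frac{\kappa(x,z/a(x))\,E_{z/a(x)}\psi(x)}{J(x)}.\tag{4.4}$$

Let $y'\in B(y,z)$, and join $y$ to $y'$ by a smooth path of length less than $z$. Consider a preimage $x$ of $y$ with $\kappa(x,u)>0$, where $u=z/a(x)$. Lift the path by $F$, starting at $x$.

By (4.3), while the lift is in $B(x,u)$, its length is at most the length of the path divided by $a(x)$, and this number is less than $u$. So the lift stays in a compact subset of $B(x,u)$, where $F$ is a local diffeomorphism. It therefore extends to the whole path, and ends at a preimage $x'\in B(x,u)$ of $y'$.

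By uniqueness of lifts in $\{J>0\}$, distinct points $x$ give distinct points $x'$. By (4.3), $\psi(x')/J(x')$ is at least the term of (4.4) indexed by $x$. Summing over $x$ and taking the infimum over $y'$ proves (4.4).

**Step 2: the functional.** Let $0<\eta\le1$. Choose a Lipschitz function $\psi_0\ge0$ with $\|\psi_0-\rho\|_1\le\eta$, and put
$$\varphi_0=\min(\psi_0,\rho),\qquad\psi_k=\mathcal L^k\psi_0,\qquad\varphi_k=\mathcal L^k\varphi_0 .$$
Since $\mathcal L$ is a positive contraction fixing $\rho$,
$$\varphi_k\le\rho\ \text{ a.e.},\qquad\|\varphi_k-\rho\|_1\le\eta,\qquad\|\psi_k-\rho\|_1\le\eta,\qquad\|\psi_k\|_1\le2.\tag{4.5}$$
Define
$$e_k(x,u)=\big(\varphi_k(x)-E_u\psi_k(x)\big)^+,\qquad W_k=\int_M\int_0^{u_0}e_k(x,u)\,\frac{du}u\,dm(x).$$
The function $e_k$ is nondecreasing in $u$. Also $e_0(x,u)\le\operatorname{Lip}(\psi_0)\,u$, so $W_0<\infty$.

**Step 3: a drift inequality.** By (4.4) and subadditivity of the positive part, for a.e. $y$ and all $z>0$,
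$$e_{k+1}(y,z)\le\sum_{F(x)=y,\ J(x)>0}\frac{\big(\varphi_k(x)-\kappa(x,z/a(x))\,E_{z/a(x)}\psi_k(x)\big)^+}{J(x)} .$$
Integrate, change variables from $y$ to $x$, and substitute $u=z/a(x)$:
$$W_{k+1}\le\int_{\{J>0\}}\int_0^{u_0/a(x)}\big(\varphi_k(x)-\kappa(x,u)E_u\psi_k(x)\big)^+\frac{du}u\,dm(x).$$

For $u\le u_0$ the integrand is at most $e_k+\gamma\min(\rho,E_u\psi_k)$. For $u>u_0$ it equals $\varphi_k\le\rho$. If $a(x)>1$, the range $u_0/a(x)<u<u_0$ is missing from the integral. On that range $u\ge t$, so $e_k(x,u)\ge e_k(x,t)$. Consequently
$$W_{k+1}+\int e_k(\cdot,t)\log^+a\,dm\le W_k+\int\rho\log^-a\,dm+\int_{\{J>0\}}\int_0^{u_0}\gamma\min(\rho,E_u\psi_k)\frac{du}u\,dm .$$

By (4.2), the set $\{J\ge\delta\}$ contributes at most $\varepsilon$ to the last term. On $\{0<J<\delta\}$ apply Lemma 3.2. We obtain
$$W_{k+1}+\int e_k(\cdot,t)\log^+a\,dm\le W_k+\Gamma,\tag{4.6}$$
where
$$\Gamma=\int\rho\log^-a\,dm+\big(\tfrac1s+\varepsilon\big)\int_{\{J<\delta\}}\rho\log\frac1J\,dm+3\varepsilon .$$
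This number is finite by Lemma 2.1(b), and it does not depend on $k$ or $\eta$.

**Step 4: conclusion.** We have $W_0<\infty$ and $W_k\ge0$. Summing (4.6) therefore gives
$$\inf_k\int e_k(\cdot,t)\log^+a\,dm\le\Gamma .$$
Since $E_t\psi_k\le S_t\psi_k$, we have $e_k(\cdot,t)\ge(\varphi_k-S_t\psi_k)^+$. By (4.5), the latter function is within $(1+C_t)\eta$ of $(\rho-S_t\rho)^+$ in $L^1$. Letting $\eta\to0$,
$$\int(\rho-S_t\rho)^+\log^+a\,dm\le\Gamma .$$

On $\{J\ge\delta\}$ we have $\log^+a\ge p_F-\varepsilon$ and $\log^-a\le\log^-\sigma+\varepsilon$. On $\{J<\delta\}$ we have $p_F=0$, because $\sigma^d\le J<1$, and $\log^-a\le(1+\varepsilon)\log(1/J)$. Hence
$$\int p_F(\rho-S_t\rho)^+dm\le\int_{\{J\ge\delta\}}\rho\log^-\sigma\,dm+\big(1+\tfrac1s+2\varepsilon\big)\int_{\{J<\delta\}}\rho\log\frac1J\,dm+5\varepsilon .$$
Multiply by $c$, use (4.1), and add $\int\rho\log J\,dm$ to both sides. The integrals over $\{J<\delta\}$ cancel, leaving
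$$\int\rho\log J\,dm+c\int p_F(\rho-S_t\rho)^+dm\le\int_{\{J\ge\delta\}}\rho\,(\log J+\log^-\sigma)\,dm+5\varepsilon .$$
Finally, $\log J+\log^-\sigma\le\Sigma_F$ and $\Sigma_F\ge0$. ∎

## 5. Proofs of the remaining statements

**Proof of Theorem 3.** The case $r=\infty$ follows from the finite cases, so let $r<\infty$. It suffices to work along a subsequence as in Lemma 2.2, and we use its notation $g_R,g,w$. Fix $0<c<1-1/r$, $\varepsilon>0$ and $N\ge1$. Put $F_n=f_n^N$ and $F=f^N$. Then $\{F_n\}$ is bounded in $C^r$, and $F_n\to F$ in $C^1$.

Write $\mu_n=\mu_n'+\mu_n''$, where $\mu_n'$ is the restriction of $\mu_n$ to the set on which all exponents of $f_n$ are positive. Both parts are invariant. By admissibility, $\mu_n'=\rho_n'm$ with $\rho_n'\le\rho_n$. Ruelle's inequality gives
$$Nh_{\mu_n'}(f_n)\le\int\rho_n'\log J_{F_n}\,dm .$$
Apply Proposition 4.1 to $\mu_n'$ and (1.3) to $\mu_n''$. Since $(\rho_n'-S_t\rho_n')^+\ge\rho_n'-\min(\rho_n,S_t\mu_n)$, we get, for all $n$ and all $t\le t_0$,
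$$Nh_n\le\int(\Sigma_{F_n}-c\,p_{F_n})\,d\mu_n+c\int p_{F_n}\min(\rho_n,S_t\mu_n)\,dm+5\varepsilon.\tag{5.1}$$

We claim that
$$\lim_{t\to0}\ \limsup_{n\to\infty}\int\big(\min(\rho_n,S_t\mu_n)-\min(\rho_n,\rho)\big)^+dm=0.\tag{5.2}$$

For small fixed $t$, spheres of radius $t$ are $m$-null. By Fubini's theorem, $\mu(\partial B(x,t))=0$ for $m$-a.e. $x$. So $S_t\mu_n\to S_t\mu$ boundedly and almost everywhere, and we may replace $S_t\mu_n$ by $S_t\mu$ in (5.2).

Let $\eta>0$ and $A_t=\{S_t\mu>\rho+\eta\}$. By the differentiation theorem for measures, $m(A_t)\to0$ as $t\to0$. Outside $A_t$ the integrand is at most $\eta$. On $A_t$ it is at most
$$\rho_n\mathbf 1_{\{\rho_n\le R\}}+C_t\mathbf 1_{\{\rho_n>R\}} .$$
The upper limit in $n$ is thus at most $\eta+\int_{A_t}g\,dm+C_t/R$, for every $R$. Letting $R\to\infty$, then $t\to0$, then $\eta\to0$ proves (5.2).

In (5.1), let $n\to\infty$, then $t\to0$, then $\varepsilon\to0$. This gives
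$$N\limsup_nh_n\le\int\Sigma_{f^N}\,d\mu-c\int p_{f^N}\,d(\mu-wm).$$
Here $wm\le\mu$. Moreover $\Sigma_{f^N}/N\to\Lambda^u$ and $p_{f^N}/N\to\lambda_d^+$, boundedly and $\mu$-a.e. Divide by $N$, and let $N\to\infty$ and $c\to1-1/r$. Since $\int\lambda_d^+\,d\omega_n\to\int\lambda_d^+w\,dm$, the theorem follows. ∎

**Proof of Theorem 1.** Write $\mu=\rho m$. Then $D_n=\int(\rho-\rho_n)^+dm$, and $h_\mu(f)=\int\Lambda\,d\mu=\int\Lambda^u\,d\mu$ by (2.1). Theorems 2(a) and 3 give
$$\Big(1-\frac1r\Big)\int\lambda_d\,(\rho-\rho_n)^+dm-o(1)\le h_\mu(f)-h_n\le\int\Lambda\,(\rho-\rho_n)^+dm+o(1).$$
For ergodic $\mu$ this is (1.1).

In general, $\Lambda$ is bounded $\mu$-a.e., so $D_n\to0$ implies $h_n\to h_\mu(f)$. Conversely, if $h_n\to h_\mu(f)$, then $\int\lambda_d(\rho-\rho_n)^+dm\to0$. For every $\eta>0$,
$$D_n\le\mu\{\lambda_d<\eta\}+\eta^{-1}\int\lambda_d\,(\rho-\rho_n)^+dm .$$
Since $\mu$ is expanding, $D_n\to0$. The examples are constructed in Section 6. ∎

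**Proof of Corollary 4.** For $d=1$ and $r=\infty$, Theorem 3 reads $h_n\le\int\lambda_1^+\,d\omega_n+o(1)$. The measure $\rho m$ is invariant, so $\lambda_1\ge0$ a.e. on $\{\rho>0\}$. Theorem 2(a) gives the reverse inequality, which proves (a).

For (b), recall that a quadratic map has at most one acip, which is therefore ergodic (Blokh–Lyubich; see [MS, Chapter V]). By (2.1), $\lambda_1=H(a)$ a.e. on $\{\rho_a>0\}$. The formula is trivial at parameters $b$ without an acip.

Let $b_n\to a$ be parameters with acips $\mu_n$, and pass to a subsequence with $\mu_n\to\mu$. The absolutely continuous part of $\mu$ is invariant, so its density is at most $\rho_a$. Part (a) gives the upper bound. Theorem 2(a), applied to $\rho_a$, gives the lower bound. ∎

**Proof of Corollary 5.** Each $F_n$ has a unique invariant probability density $\pi_n$, and $\pi_n\le C$ uniformly [AOT, §2.1 and Proposition 3.1]. The measure $\mu_n$ is the normalization of
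$$\mu_n^*=\sum_{j\ge0}(f_n^j)_*\big(\pi_n\mathbf 1_{\{\tau_n>j\}}m\big),$$
which has mass at least $1$.

Let $L\ge1$ bound all the $J_{f_n}$. Consider a branch domain $U$ of $F_n$ with return time $\tau_n(U)\le N$. For $j<\tau_n(U)$, the map $f_n^j$ is injective on $U$. By bounded distortion,
$$1/J_{f_n^j}\le L^N/J_{F_n}\le CL^Nm(U)\quad\text{on }U .$$
So these branches together contribute to $\mu_n^*$ a density at most $C'NL^N$. The other branches contribute mass at most $C\int_{\{\tau_n>N\}}\tau_n\,dm$. In both cases (i) and (ii) the $\tau_n$ are uniformly integrable, and hence so are the $\rho_n$.

In case (ii), every weak limit of $(\mu_n)$ is then an acip of $f$. Thus $\mu_n\to\mu$, and Theorem 2(b) applies.

In case (i), $m\{\tau_n\ne\tau\}\to0$. For continuous $\varphi$ it follows that
$$\varphi\circ F_n\to\varphi\circ F\quad\text{and}\quad\sum_{j<\tau_n}\varphi\circ f_n^j\to\sum_{j<\tau}\varphi\circ f^j\qquad\text{in }L^1 .$$
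By the first convergence, every weak-star limit of $(\pi_n)$ in $L^\infty$ is the invariant density of $F$. The second then gives $\mu_n\to\mu$. The measure $\mu$ is expanding [AOT, Lemma 4.1], so Theorem 2(b) applies. ∎

## 6. Optimality

### 6.1. The constants in Theorem 1

We adapt the classical device of inserting a small oscillating branch at a flat critical point; compare [B].

Let $T(x)=2x^2-1$, and let $\mu$ be the arcsine law on $[-1,1]$. It is a mixing acip with entropy and exponent $\log2$. Put $I=[4,6]$ and $I^+=[3.5,6.5]$. Let $f$ be a $C^\infty$ map of $\mathbb R/20\mathbb Z$ equal to $T$ on $[-2,2]$ and to $0$ on $I^+$. For each $r\in(1,\infty]$ we construct $C^\infty$ maps $f_n\to f$ in $C^r$, with acips $\mu_n\to\mu$, such that
$$D_n\to1,\qquad h_n\to\frac{\log2}r.\tag{6.1}$$

**Model maps.** Let $\chi$ be the odd function whose derivative is proportional to $\exp(-1/\sin^2\theta)$ and which satisfies $\chi(\pi)=1$. For integers $k\ge1$, the formula
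$$\Theta_k(\theta)=10\theta+2\pi k\chi(\theta)$$
defines a smooth expanding map of $\mathbb R/2\pi\mathbb Z$. The function $1/\Theta_k'$ is at most $1/10$ and has variation at most $4/10$. So the smooth invariant density $\zeta_k$, relative to normalized length, satisfies
$$\operatorname{Var}\zeta_k\le\operatorname{Var}(\zeta_k/\Theta_k')\le\tfrac1{10}\operatorname{Var}\zeta_k+\tfrac4{10}(1+\operatorname{Var}\zeta_k).$$
Hence $\zeta_k\le2$. Since $\log\Theta_k'/\log k\to1$ boundedly and almost everywhere, the entropy of this acip is $(1+o(1))\log k$.

Define $Q_k$ on $[-1,1]$ by $Q_k(\cos\theta)=\cos\Theta_k(\theta)$. As a two-to-one factor, it has an acip with the same entropy. The $j$-th derivative of $\cos\Theta_k(\theta)-\cos10\theta$ is $O(k^{\max(j,1)}|\sin\theta|^l)$ for every $l$. Therefore $Q_k$ extends smoothly outside $[-1,1]$ by the Chebyshev polynomial of degree $10$, and its $C^j$ norm on $[-2,2]$ is $O(k^j)$. Conjugating by a translation, we regard $Q_k$ as a map preserving $I$.

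**A long excursion.** Choose a periodic orbit $O\subset(-1,1)$ of $T$ whose uniform measure is close to $\mu$. If its period is $q$, its multiplier is $\pm2^q$. Choose $y$ close to $0$ which is eventually mapped into $O$. Choose also a backward $T$-orbit $z_0=0,z_1,z_2,\dots$ converging to $O$. Since $0\mapsto-1\mapsto1$, the forward orbit of $y$ and the points $z_j$, $j\ge1$, stay away from $0$.

Take a $C^\infty$-small perturbation $\tilde f$ of $f$ such that:

- $\tilde f=y$ on $I^+$;
- $\tilde f=T$ on $[-2,2]$ outside a very small neighbourhood of $0$;
- $\tilde f=T-\eta$ on $[-\sqrt\eta,\sqrt\eta]$, for some small $\eta>0$.

The pullbacks of $I^+$ by the positive branch of $T$ converge to $1$ from the right. Their preimages by the negative branch converge to $-1$ from the left. One of these preimages lies in $(-1-\eta,-1)$, and so pulls back diffeomorphically under $\tilde f$ to an interval near $0$. Continue pulling back along $(z_j)$, then many times around $O$, and finally along the orbit of $y$.

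Linearizing $T^q$ at a point of $O$, we obtain for arbitrarily large $\tau$ an inverse branch $G_\tau$ of $\tilde f^{\,\tau-1}$ on $I^+$ with
$$\|G_\tau-y\|_{C^j}\le C_j2^{-\tau}\qquad(j\ge0).$$
The intervals $\tilde f^{\,i}(G_\tau I^+)$, $0\le i\le\tau-2$, lie in $[-2,2]$. All but boundedly many of them lie in any given neighbourhood of $O$.

**The perturbation.** Fix a smooth cutoff $\beta$ equal to $1$ on $I$. Take its support in the interior of $I^+$, and so close to $I$ that every $Q_k$ maps the support into $I^+$. Put
$$f_{\tau,k}=\tilde f+\beta\cdot(G_\tau\circ Q_k-y).$$
Then $\|f_{\tau,k}-\tilde f\|_{C^j}\le C_j2^{-\tau}k^j$ for integers $j\ge0$, and by interpolation for all real $j\ge0$.

The first return map of $f_{\tau,k}$ to $I$ is $Q_k$, with constant return time $\tau$. Spreading the acip of $Q_k$ along this cycle gives an acip of $f_{\tau,k}$, whose entropy is that of the acip of $Q_k$ divided by $\tau$.

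Take $k=\lfloor2^{\tau/r}/\tau\rfloor$ if $r<\infty$, and $k=1$ if $r=\infty$. As $\tau\to\infty$, the maps converge to $\tilde f$ in $C^r$ and the entropies converge to $(\log2)/r$. The acips concentrate on the finite set $O$ and converge to its uniform measure, so their total variation distance from $\mu$ tends to $1$. A diagonal choice of $O$, $\tilde f$ and $\tau$ gives (6.1).

By (6.1), the left bound in (1.1) is attained for $d=1$. Taking the product with the doubling map of $\mathbb T^{d-1}$ and its Lebesgue measure attains it in dimension $d$. The $d$-fold product of the example for $r=\infty$ has $h_n\to0$ and $D_n\to1$, so it attains the right bound for every $r$. This completes the proof of Theorem 1. It also shows that weak continuity of acips does not imply continuity of entropy.

### 6.2. Negative exponents cannot be allowed

Let $(\phi_t)$ be a smooth volume-preserving Anosov flow on a closed manifold $X$. On $(\mathbb R/\mathbb Z)\times X$ consider
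$$f_a(\theta,x)=\big(\theta+a,\ \phi_{\cos2\pi\theta}(x)\big).$$
These maps depend smoothly on $a$ and preserve the same volume.

For $a\notin\mathbb Z$, the function $\cos2\pi\theta$ is a smooth coboundary over the rotation by $a$. So $f_a$ is conjugate to the product of that rotation with the identity, and has zero entropy. The entropy of $f_0$ is $h_{\rm vol}(\phi_1)\int_0^1|\cos2\pi\theta|\,d\theta>0$. Thus the assumptions on the exponents of $\mu$ in Theorems 1 and 2(b) cannot be dropped.
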